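\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}
\newcommand\C{\mathbb{C}}
\newcommand\CP{\mathbb{CP}}
\newcommand\Oscr{\mathscr{O}}
\newcommand\Cscr{\mathscr{C}}

\begin{document}

\begin{center}
{\bf\LARGE The Oka principle for holomorphic embeddings\\[2mm] of Stein manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

{\small
\noindent{\bf Abstract}\ \
We prove that a Stein manifold of dimension $n\ge2$ embeds holomorphically in $\C^q$, $q>n$, whenever it immerses there. The embedding need not be proper, but its image is closed in a Runge domain, and the homotopy class of its differential can be prescribed. Hence every Stein manifold of dimension $n\ge 2$ embeds in $\C^{[3n/2]}$. This dimension is optimal, and it is one less than the optimal dimension for proper embeddings. Parallelizable Stein manifolds embed as hypersurfaces. We also determine which vector bundles over Stein manifolds of dimension at least two are biholomorphic to Runge domains in Euclidean spaces.

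\smallskip
\noindent{\bf Keywords}\ \ Stein manifold, holomorphic embedding, Oka principle, Runge domain

\noindent{\bf MSC (2020):}\ \ 32Q40, 32Q56, 32E20, 32M17

}

\section{Introduction}\label{sec:intro}

Every Stein manifold $X$ of dimension $n\ge 2$ admits a proper holomorphic embedding in $\C^{[3n/2]+1}$ (Eliashberg and Gromov \cite{EG92}, Sch\"urmann \cite{Sch}). For a given $X$ one expects a smaller dimension to suffice, and for immersions this is well understood. Call a continuous injective complex vector bundle map $\theta:TX\to X\times\C^q$ a {\em formal immersion}. If $q>n$, then every formal immersion is homotopic to the differential of a holomorphic immersion $X\to\C^q$. This is the Oka principle of Gromov and Eliashberg \cite{GE71}; see also \cite[Sect.\ 2.1.5]{Gromov}.

It has been an open problem whether the same holds for embeddings. Transverse double points cannot be removed by a small perturbation, and the method of \cite{EG92,Sch} eliminates them only when $q>3n/2$. For $n=1$ and $q=2$ the problem is that of Bell and Narasimhan \cite{BN}, who asked whether every open Riemann surface embeds, not necessarily properly, in $\C^2$. We refer to \cite{F18} for a survey. In this paper we solve the problem for all $q>n\ge2$.

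By an {\em embedding} we mean a holomorphic immersion which is a homeomorphism onto its image. Properness is not required. A {\em Runge domain} is a pseudoconvex open set in $\C^q$, possibly disconnected, on which polynomials are dense among holomorphic functions. The following is a special case of our main result, Theorem \ref{th:main}.

\begin{theorem}\label{th:iff}
Let $X$ be a Stein manifold of dimension $n\ge2$ and let $q>n$. The following are equivalent.
\begin{enumerate}[\rm (a)]
\item There is a formal immersion $TX\to X\times\C^q$.
\item There is a holomorphic embedding $X\to\C^q$.
\item $X$ is biholomorphic to a closed submanifold of a Runge domain in $\C^q$.
\end{enumerate}
\end{theorem}

Condition (a) is topological, and obstruction theory gives the following.

\begin{corollary}\label{cor:dim}
Every Stein manifold $X$ of dimension $n\ge2$ embeds holomorphically in $\C^{[3n/2]}$. If $X$ is homotopy equivalent to a CW complex of dimension $k$, then it embeds in $\C^{n+\max\{1,[k/2]\}}$. If $X$ is parallelizable, then it embeds in $\C^{n+1}$.
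\end{corollary}

\begin{proof}
Formal immersions are sections of a bundle whose fibre, the Stiefel manifold of $n$-frames in $\C^q$, is $2(q-n)$-connected. A section exists if $k\le 2(q-n)+1$, that is, if $q-n\ge[k/2]$. For a Stein manifold we may take $k=n$. The last claim is immediate from Theorem \ref{th:iff}.
\end{proof}

In particular, every Stein surface embeds in $\C^3$, and every contractible Stein manifold of dimension $n\ge2$ embeds in $\C^{n+1}$. To our knowledge, the best dimension previously known for all Stein manifolds of dimension $n$ was $[3n/2]+1$, even for nonproper embeddings.

\begin{example}\label{ex:Forster}
Let $S$ be the complement of a smooth conic in $\CP^2$. Put $X=S^m$ if $n=2m$, and $X=S^m\times\C$ if $n=2m+1$. Forster \cite{Forster} showed that $X$ has no holomorphic immersion in $\C^{[3n/2]-1}$ and no proper holomorphic embedding in $\C^{[3n/2]}$. Thus the first statement of Corollary \ref{cor:dim} is sharp, and the Runge domain in Theorem \ref{th:iff} (c) cannot in general be all of $\C^q$.
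\end{example}

We also obtain embeddings in codimension zero.

\begin{theorem}\label{th:tubes}
Let $E$ be a holomorphic vector bundle of rank $r\ge1$ on a Stein manifold $X$ of dimension $n\ge2$. The total space of $E$ is biholomorphic to a Runge domain in $\C^{n+r}$ if and only if $TX\oplus E$ is topologically trivial. In particular, if $X$ is parallelizable then $X\times\C$ is biholomorphic to a Runge domain in $\C^{n+1}$.
\end{theorem}

\begin{proof}
The condition is necessary because $TX\oplus E$ is the tangent bundle of the total space along the zero section. Conversely, a trivialization of $TX\oplus E$ gives a formal immersion with cokernel $E$. The normal bundle of the embedding furnished by Theorem \ref{th:main} is topologically isomorphic to $E$, hence holomorphically isomorphic to $E$ by Grauert's Oka principle.
\end{proof}

The closest earlier result is that of Forstneri\v c and Wold \cite{FWtubes}. They proved that the normal bundle of an embedding $X\to\C^q$ with polynomially convex image is biholomorphic to a Runge domain. Their theorem starts from an embedding, and what we add is that the embedding exists. Cieliebak and Eliashberg \cite{CE15} characterized polynomially convex domains in $\C^q$, $q\ge3$, up to smooth isotopy. There the complex structure is allowed to change, whereas here it is given.

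Our method leaves the following questions untouched. Part (b) is the problem of Bell and Narasimhan.

\begin{problem}
(a) Does every parallelizable Stein manifold of dimension $n\ge 2$ admit a {\em proper} holomorphic embedding in $\C^{n+1}$?

(b) Does Theorem \ref{th:iff} hold for $n=1$ and $q=2$?
\end{problem}

We now state the result from which the others follow.

\begin{theorem}\label{th:main}
Let $X$ be a Stein manifold of dimension $n\ge2$, let $q>n$, and let $\theta:TX\to X\times\C^q$ be a formal immersion. There is a holomorphic embedding $f:X\to\C^q$ such that
\begin{enumerate}[\rm (i)]
\item $df$ is homotopic to $\theta$ through formal immersions, and
\item $f$ extends to a biholomorphic map from the total space of its normal bundle onto a Runge domain in $\C^q$.
\end{enumerate}
If $f_0$ is an embedding of a neighbourhood of a compact $\Oscr(X)$-convex set $K\subset X$ and $\theta=df_0$ on that neighbourhood, then $f$ can be chosen as close as desired to $f_0$ on $K$.
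\end{theorem}

The main idea comes from the paper of Forstneri\v c and Wold on Oka domains \cite[Sect.\ 2]{FWOka}. They construct holomorphic families of Fatou--Bieberbach domains outside a polynomially convex set by contracting the fibres of a projection towards a section, while the given set stays almost fixed. See also Kusakabe \cite{Kusakabe} and \cite{FWMRL}, and Forstneri\v c and Ritter \cite{FRi} for a version without parameters. In those papers the set to be avoided is given in advance. We take for it the part of $X$ that has already been embedded.

This set is attached to the piece that we wish to enlarge, so it cannot be kept fixed in its entirety. However, the automorphisms in the construction preserve the parameter. We arrange that the points of attachment and the new piece lie over disjoint sets of parameter values, and then they cannot collide.

Section \ref{sec:families} gives the form of the construction that we need. To use it repeatedly we must restore polynomial convexity after every step. In Section \ref{sec:convex} we show that in positive codimension a small perturbation achieves this. Sections \ref{sec:noncrit} and \ref{sec:crit} extend an embedding across the noncritical and the critical levels of an exhaustion function, following the scheme of \cite{F03}. Theorem \ref{th:main} is proved in Section \ref{sec:proof}.

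\section{Holomorphic families of automorphisms displacing a polynomially convex set}\label{sec:families}

We write points of $\C^q$ as $(\zeta,y)\in\C\times\C^{q-1}$. We recall the Anders\'en--Lempert theorem \cite{AL,FR} and its version with a parameter \cite{Kut05}; see also \cite[Sect.\ 4.9]{F17} and \cite{Kut20}.

\begin{theorem}\label{th:AL}
Let $\Omega\subset\C^q$, $q\ge2$, be a Runge domain. Let $\Phi_t:\Omega\to\C^q$ $(t\in[0,1])$ be a smooth isotopy of injective holomorphic maps such that $\Phi_0$ is the identity and every $\Phi_t(\Omega)$ is Runge. Then the isotopy can be approximated, uniformly on compacts in $[0,1]\times\Omega$, by continuous paths of automorphisms of $\C^q$ starting at the identity. If $q\ge3$ and every $\Phi_t$ preserves the coordinate $\zeta$, then $\Phi_1$ can be approximated by automorphisms preserving $\zeta$.
\end{theorem}

We also use the original form of the theorem \cite{AL}: a biholomorphic map from a convex domain in $\C^q$ onto a Runge domain is a locally uniform limit of automorphisms.

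The next result is a single step in the construction of families of Fatou--Bieberbach domains in \cite[Sect.\ 2]{FWOka}.

\begin{proposition}\label{prop:push}
Let $q\ge3$. Let $W\subset\C^q$ be a bounded convex domain which contains $\zeta(W)\times\{0\}$. Let $\Lambda\subset\C^q\setminus\overline W$ be a compact set such that $\Lambda\cup\overline W$ is polynomially convex. Given compact sets $C\subset W$ and $V\subset\zeta(W)\times\C^{q-1}$, there is an automorphism $\Psi$ of $\C^q$ which preserves $\zeta$, is as close as desired to the identity on $C$, and satisfies $\Psi(\Lambda)\cap V=\varnothing$.
\end{proposition}

\begin{proof}
Put $\sigma_t(\zeta,y)=(\zeta,ty)$. Then $\sigma_t(W)\subset W$ for $0<t\le1$, and we can fix $s\in(0,1)$ with $\sigma_s(V)\subset W$. The set $\Lambda\cup\overline W$ has a Runge neighbourhood which is a disjoint union of open sets $\Omega'\supset\Lambda$ and $\Omega''\supset\overline W$. Since $\sigma_t(W)$ is a convex subset of $\Omega''$, the domain $\Omega'\cup\sigma_t(W)$ is Runge for every $t\in(0,1]$.

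Apply Theorem \ref{th:AL} to the isotopy which is the identity on $\Omega'$ and equals $\sigma_t$ on $W$, with $t$ decreasing from $1$ to $s$. We obtain an automorphism $\psi$ preserving $\zeta$ which is close to the identity on $\Lambda$ and close to $\sigma_s$ on $C$. If the approximation is good enough, then $\psi(\Lambda)$ is disjoint from $\sigma_s(V)$. Take $\Psi=\sigma_s^{-1}\circ\psi$.
\end{proof}

\section{Polynomial convexity of embedded compact sets}\label{sec:convex}

Manifolds have pure dimension but need not be connected. We say that a map $f$ {\em embeds} a compact set $K$ if it is an injective holomorphic immersion of a neighbourhood of $K$ into $\C^q$. For this it suffices that $f$ be holomorphic near $K$, injective on $K$, and immersive at the points of $K$. Approximation on $K$ will mean uniform approximation on $K$ of a map and its first derivatives. We write $\widehat L$ for the polynomial hull of a compact set $L\subset\C^q$.

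\begin{lemma}\label{lem:criterion}
Let $K$ be a compact $\Oscr(Y)$-convex set in a Stein manifold $Y$, let $U\Subset Y$ be an open neighbourhood of $K$, and assume that $f$ embeds $\overline U$.
\begin{enumerate}[\rm (a)]
\item If $\widehat{f(K)}\cap f(bU)=\varnothing$, then $f(K)$ is polynomially convex.
\item If $f(K)$ is polynomially convex, then $K$ has a neighbourhood $U'\subset U$ such that $f'(K')$ is polynomially convex for every compact $\Oscr(Y)$-convex set $K'\subset U'$ and every holomorphic map $f'$ close enough to $f$ on a fixed neighbourhood of $\overline U$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose a Stein neighbourhood $\Omega$ of $\widehat{f(K)}$ disjoint from $f(bU)$. Then $Z=f(U)\cap\Omega$ is a closed submanifold of $\Omega$. By the Oka--Weil theorem, the modulus of any function in $\Oscr(\Omega)$ has the same maximum on $\widehat{f(K)}$ as on $f(K)$. Since $Z$ is the common zero set of such functions, $\widehat{f(K)}\subset Z$. For $\phi\in\Oscr(Y)$, the function $\phi\circ f^{-1}$ extends holomorphically from $Z$ to $\Omega$. As $K$ is $\Oscr(Y)$-convex, it follows that $\widehat{f(K)}=f(K)$.

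(b) Choose a compact polynomially convex neighbourhood $L$ of $f(K)$ disjoint from $f(bU)$, and $U'\Subset U$ such that $f(\overline{U'})$ lies in the interior of $L$. If $f'$ is close to $f$, then it embeds $\overline U$, maps $U'$ into $L$, and maps $bU$ outside $L$. Now apply (a).
\end{proof}

The following is the main result of this section. It uses positive codimension in an essential way.

\begin{proposition}\label{prop:convex}
Let $K$ be a compact $\Oscr(X)$-convex set in a Stein manifold $X$ of dimension $n<q$. Every map $f$ which embeds $K$ in $\C^q$ can be approximated on $K$ by holomorphic maps $F:X\to\C^q$ which embed $K$ and for which $F(K)$ is polynomially convex.
\end{proposition}

\begin{proof}
Choose a smooth strongly plurisubharmonic exhaustion function $\rho$ on $X$ such that $\rho<0$ on $K$ and $f$ embeds $X_3$, where $X_c=\{\rho\le c\}$.

A map $g:X\to\C^n$ is {\em almost proper} if the connected components of the preimage of any compact set are compact. By Bishop's theorem such maps are dense in $\Oscr(X)^n$; see \cite{Bishop} and \cite[Sect.\ VII.C]{GR}. Together with the Oka--Weil theorem, this lets us assume that
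\[
f=(g,h):X\to\C^n\times\C^{q-n}
\]
is holomorphic on $X$, that $f$ embeds $X_2$, and that $g$ is almost proper. The tubular neighbourhood theorem gives an open set $\mathcal N\supset f(X_2)$ in $\C^q$ and a holomorphic map $r:\mathcal N\to X$ with $r\circ f=\mathrm{Id}$ on $X_2$.

\smallskip
{\em Step 1: There are holomorphic maps $F:X\to\C^q$, arbitrarily close to $f$ on $X_1$, with $\widehat{F(X_1)}\subset\mathcal N$.}

Choose a closed polydisc $\Delta'\supset g(X_2)$ and an open polydisc $\Delta\supset\Delta'$. Let $\Pi$ be the union of the finitely many components of $g^{-1}(\Delta)$ that meet $X_2$. The map $g:\Pi\to\Delta$ is proper, and its fibres are finite because $X$ is Stein.

For $b\in\Delta'$ choose a number $c_b\in(1,2)$ which is not a value of $\rho$ on the fibre $\Pi\cap g^{-1}(b)$. The union of $X_{c_b}$ and a finite set is $\Oscr(X)$-convex. Hence the points of the fibre outside $X_{c_b}$ have a compact neighbourhood $Z_b$, disjoint from $X_{c_b}$, such that $X_{c_b}\cup Z_b$ is $\Oscr(X)$-convex. This union is a neighbourhood of the whole fibre. By properness there is a closed ball $S_b\subset\Delta$ centred at $b$ with
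\begin{equation}\label{eq:sheets}
\Pi\cap g^{-1}(S_b)\subset X_{c_b}\cup Z_b .
\end{equation}
Cover $\Delta'$ by finitely many of these balls $S_1,\dots,S_m$, and number them so that the corresponding levels satisfy
\[
c_1\ge c_2\ge\dots\ge c_m .
\]

Fix $R>\max_{X_1}|h|$ and put $h_0=h$. By the Oka--Weil theorem we choose successively holomorphic maps $h_i:X\to\C^{q-n}$ such that $h_i$ is very close to $h_{i-1}$ on $X_{c_i}$ and $|h_i|>R$ on $Z_i$. Put $f_i=(g,h_i)$. Since the levels decrease, $f_i$ is close to $f$ on $X_{c_i}$. We may therefore assume that $f_i(X_{c_i})\subset\mathcal N$ and $|h_i|<R$ on $X_1$.

The map $f_i:\Pi\to\Delta\times\C^{q-n}$ is proper. Its image is thus a closed analytic subset of the convex domain $\Delta\times\C^{q-n}$, and so it contains $\widehat{f_i(X_1)}$. This hull also lies in $\Delta'\times\{|w|\le R\}$, which does not meet $f_i(Z_i)$. By \eqref{eq:sheets},
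\begin{equation}\label{eq:overSi}
\widehat{f_i(X_1)}\cap(S_i\times\C^{q-n})\subset f_i(X_{c_i})\subset\mathcal N .
\end{equation}
A polynomially convex set has a basis of polynomially convex neighbourhoods. Hence the inclusion of the left side of \eqref{eq:overSi} in $\mathcal N$ persists when $f_i$ is replaced by a map close enough to it on $X_1$. We make the later approximations so close that this applies to $F=f_m$ for every $i$. Then $\widehat{F(X_1)}\subset\mathcal N$.

\smallskip
{\em Step 2: If $F$ is as in Step 1 and is close enough to $f$ on $X_1$, then $F(K)$ is polynomially convex.}

For every $\phi\in\Oscr(X)$, the function $\phi\circ r$ is a uniform limit of polynomials on $\widehat{F(X_1)}$. Hence $r$ maps $\widehat{F(K)}$ into the $\Oscr(X)$-hull of $r(F(K))$. Since $r\circ F$ is close to the identity on $X_1$, this hull lies in $X_0$. For the same reason, $r\circ F$ maps $\{\rho=1/2\}$ outside $X_0$. Thus $\widehat{F(K)}$ is disjoint from $F(\{\rho=1/2\})$. The map $F$ embeds $X_{1/2}$, and Lemma \ref{lem:criterion} (a) with $U=\{\rho<1/2\}$ completes the proof.
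\end{proof}

\section{Extending an embedding across noncritical levels}\label{sec:noncrit}

From now on $X$ is a Stein manifold of dimension $n$ and $q>n\ge2$. Put $D_t=\{\zeta\in\C:|\zeta|\le t\}$. A {\em box} is a compact set $Q\subset X$ together with a holomorphic map $(\zeta,z):X\to\C\times\C^{n-1}$ which is biholomorphic near $Q$ and takes $Q$ onto $D_4\times B$, where $B$ is a closed ball centred at $0$. We identify $Q$ with $D_4\times B$.

\begin{definition}\label{def:elementary}
A pair $K\subset K'$ of compact $\Oscr(X)$-convex sets is {\em elementary} if there is a box $Q$ such that $K\cap Q$ and $K'\cap Q$ are convex, and
\[
D_4\times\{0\}\subset K,\qquad K'\cap(D_4\times bB)=\varnothing,\qquad K'\setminus K\subset D_1\times B .
\]
\end{definition}

Thus $K\cap Q$ is joined to the rest of $K$ only over the circle $|\zeta|=4$, and $K'$ is obtained by enlarging its fibres over $D_1$.

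\begin{lemma}\label{lem:chain}
Let $\rho$ be a smooth strongly plurisubharmonic function on $X$ without critical values in $[a,b]$, and assume that $\{\rho\le b\}$ is compact. Then $\{\rho\le a\}$ and $\{\rho\le b\}$ are joined by a finite chain of elementary pairs.
\end{lemma}

\begin{proof}
Let $p$ be a point with $a\le\rho(p)\le b$. There are functions $w_1,\dots,w_n\in\Oscr(X)$ which form local coordinates centred at $p$ and in which
\[
\rho=\rho(p)+2\kappa\,\Re w_n+|w|^2+o(|w|^2),\qquad\kappa>0 .
\]
Indeed, we normalize the Levi form and the gradient by a linear change, and absorb the holomorphic quadratic terms into $w_n$. In these coordinates $\rho$ is strongly convex near $p$. For $t,\lambda>0$ put
\[
\zeta=\lambda(\kappa w_n+tw_1),\qquad z=(w_1-t,w_2,\dots,w_{n-1}),\qquad B=\{|z|\le2t\}.
\]
On $\{0\}\times B$ we have $\rho-\rho(p)=|z|^2-t^2+o(t^2)$ as $t\to0$. Taking first $t$ small and then $\lambda$ large, we obtain a box $Q_p$ on which $\rho$ is strongly convex, and a number $\eta_p>0$ such that
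\[
\rho<\rho(p)-3\eta_p\ \text{ on }D_4\times\{0\},\qquad\rho>\rho(p)+3\eta_p\ \text{ on }D_4\times bB .
\]
The point $p$ has $\zeta=0$ and $|z|=t$. Hence it has a neighbourhood $V_p\subset D_1\times B$ on which $|\rho-\rho(p)|<\eta_p$.

Choose smooth functions $\chi_1,\dots,\chi_k\ge0$, with $\chi_i$ compactly supported in some $V_{p_i}$, whose sum is at most $1$ on $X$ and equals $1$ on $\{a\le\rho\le b\}$. Let $\epsilon=(b-a)/l$ for a large integer $l$. For $c=a,a+\epsilon,\dots,b-\epsilon$, the sets
\[
K_{c,i}=\{\rho-\epsilon(\chi_1+\dots+\chi_i)\le c\},\qquad i=0,\dots,k,
\]
increase from $\{\rho\le c\}$ to $\{\rho\le c+\epsilon\}$. If $\epsilon$ is small, their defining functions are strongly plurisubharmonic on $X$ and convex on each $Q_{p_j}$. In particular, the sets are $\Oscr(X)$-convex. We also take $\epsilon<\min_j\eta_{p_j}$. If $K_{c,i}\ne K_{c,i-1}$, then $V_{p_i}$ contains a point with $c<\rho\le c+\epsilon$, so $|c-\rho(p_i)|<2\eta_{p_i}$. The pair $K_{c,i-1}\subset K_{c,i}$ is then elementary with respect to $Q_{p_i}$.
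\end{proof}

We shall glue embeddings by means of Forstneri\v c's splitting lemma \cite[Theorem 4.1]{F03}.

\begin{theorem}\label{th:split}
Let $A_1,A_2$ be compact sets in a complex manifold $Y$ such that $A_1\cup A_2$ has a basis of Stein neighbourhoods and $\overline{A_1\setminus A_2}\cap\overline{A_2\setminus A_1}=\varnothing$. Given an open set $U\supset A_1\cap A_2$, there are neighbourhoods $U_j$ of $A_j$ with the following property. For every injective holomorphic map $\gamma:U\to Y$ close enough to the identity there are injective holomorphic maps $\alpha:U_1\to Y$ and $\beta:U_2\to Y$ such that $\gamma\circ\alpha=\beta$ near $A_1\cap A_2$. The maps $\alpha$ and $\beta$ tend uniformly to the identity as $\gamma$ does.
\end{theorem}

The next proposition is the central step of the paper.

\begin{proposition}\label{prop:bump}
If $K\subset K'$ is an elementary pair, then every map $f$ which embeds $K$ in $\C^q$ can be approximated on $K$ by maps which embed $K'$.
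\end{proposition}

\begin{proof}
By Proposition \ref{prop:convex} we may assume that $f(K)$ is polynomially convex. Let $Q$ be the box in Definition \ref{def:elementary}, and put
\[
P=K\cap Q,\qquad P_2=K\cap(D_2\times B),\qquad P_2'=K'\cap(D_2\times B).
\]
These sets are convex, $K\cup P_2'=K'$, and $K\cap P_2'=P_2$. The set $P$ is open and closed in the $\Oscr(X)$-convex set $K\cap\zeta^{-1}(D_4)$, so it is $\Oscr(X)$-convex. By Lemma \ref{lem:criterion} (b), $f(P)$ is polynomially convex.

\smallskip
{\em Step 1: Thickening.}
Over a Stein neighbourhood of $K$, realize the normal bundle of $f$ as a holomorphic subbundle of the trivial bundle with fibre $\C^q$, complementary to the image of $df$. It is trivial over a convex neighbourhood of $P$. Gluing it to the trivial bundle over a neighbourhood of $K'\cap Q$, we extend it to a Stein neighbourhood of $K'$. Let $Y$ be the total space, $\pi$ the projection, and regard $K'$ as a subset of the zero section.

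The manifold $Y$ is Stein of dimension $q$, and $K$ and $K'$ are $\Oscr(Y)$-convex. Near $K'\cap Q$ we identify $Y$ with an open set in $\C^q$, using the coordinates $(\zeta,z)$ and the fibre coordinates. The map $F(x,v)=f(x)+v$ is biholomorphic near $K$ in $Y$.

By Lemma \ref{lem:criterion} (b), applied in $\C^q$ to the convex set $P$, there is a convex neighbourhood $W_0\subset\C^q$ of $P$ which $F$ maps biholomorphically onto a Runge domain. By the same lemma, applied in $Y$, there is a compact $\Oscr(Y)$-convex neighbourhood $L$ of $K$ such that $F$ embeds $L$ and $F(L)$ is polynomially convex. Write
\[
L_Q=L\cap\pi^{-1}(Q),\qquad L'=L\setminus\pi^{-1}(\mathring Q).
\]
Taking $L$ small, we ensure that $L_Q\subset W_0$ and that $L_Q$ has no points over $D_4\times bB$. Then $L=L_Q\cup L'$, and $|\zeta|=4$ on $L_Q\cap L'$.

Denote by $A(\delta)$ the open $\delta$-neighbourhood of a set $A\subset\C^q$. Fix $\delta\in(0,1/4)$ such that $\overline{P_2(3\delta)}\subset L_Q$. We shall apply Theorem \ref{th:split} with $A_1=K$, $A_2=P_2'$ and $U=P_2(\delta)$. Its separation condition holds because $P_2'\setminus K\subset D_1\times\mathring B$, while $K\setminus P_2$ is disjoint from $D_2\times B$. All these data are now fixed and do not depend on the approximations that follow.

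\smallskip
{\em Step 2: Clearing room for $P_2'$.}
Since $F|_{W_0}$ is a limit of automorphisms, there is an automorphism $\Phi$ of $\C^q$ such that $F_1=\Phi\circ F$ is as close as desired to the identity on $L_Q$. The polynomially convex set $F_1(L)\cap\{|\zeta|\le3\}$ is the union of the compact sets
\[
T=F_1(L_Q)\cap\{|\zeta|\le3\},\qquad\Lambda=F_1(L')\cap\{|\zeta|\le3\}.
\]
They are disjoint, because $F_1$ is injective on $L$ and maps $L_Q\cap L'$ into $\{|\zeta|>3\}$.

Put $W=P_2(2\delta)$. This convex domain contains $\zeta(W)\times\{0\}$. Since $F_1$ is close to the identity on $\overline{P_2(3\delta)}$, we have $\overline W\subset T$. The set $\Lambda\cup\overline W$ is polynomially convex, as one sees by applying the Oka--Weil theorem on $\Lambda\cup T$ to functions that vanish near $\Lambda$ and are polynomials near $T$.

Apply Proposition \ref{prop:push} with $C=\overline{P_2(3\delta/2)}$ and $V=\overline{P_2'(\delta)}$. Let $\Psi$ be the resulting automorphism, and put $F_2=\Psi\circ F_1$. Then $F_2$ is as close as desired to the identity on $P_2(\delta)$. Since $\Psi$ preserves $\zeta$, the function $\zeta\circ F_2$ is close to $\zeta$ on all of $L_Q$. Furthermore,
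\begin{equation}\label{eq:free}
F_2(L')\cap V=\varnothing .
\end{equation}
Indeed, a point of $F_1(L')$ either lies in $\Lambda$, which $\Psi$ moves off $V$, or has $|\zeta|>3$, whereas $|\zeta|<3$ on $V$.

\smallskip
{\em Step 3: Gluing.}
Regard $\gamma=F_2|_{P_2(\delta)}$ as a map into $Y$, and let $\alpha$ and $\beta$ be given by Theorem \ref{th:split}. The maps $F_2\circ\alpha$ near $K$ and $\beta$ near $P_2'$ agree near $P_2$. Together they define a locally biholomorphic map $G$ from a neighbourhood of $K'$ in $Y$ to $\C^q$.

We claim that $G$ is injective on $K'$ if the approximations are close enough. It is injective on $K$ and on $P_2'$, so it remains to compare points $x\in K\setminus P_2$ and $x'\in P_2'\setminus K$. Since $|\zeta(x')|\le1$, we have
\[
G(x')=\beta(x')\in V\cap\{|\zeta|<3/2\}.
\]
The point $\alpha(x)$ lies in $L$. If it lies in $L'$, then $G(x)\notin V$ by \eqref{eq:free}. Suppose that it lies in $L_Q$. The compact sets $\overline{K\setminus P_2}$ and $L_Q\cap\{|\zeta|\le7/4\}$ are disjoint and were fixed in Step 1, so $|\zeta(\alpha(x))|>7/4$ when $\alpha$ is close to the identity. It follows that $|\zeta(G(x))|>3/2$. In both cases $G(x)\ne G(x')$, which proves the claim.

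The restriction of $(\Psi\circ\Phi)^{-1}\circ G$ to the zero section therefore embeds $K'$. Near $K$ it equals $F\circ\alpha$. As $F$ is fixed and $\alpha$ is close to the identity on a fixed neighbourhood of $K$, this map approximates $f$ on $K$.
\end{proof}

We must also keep track of the formal immersion. A pair $(f,\theta)$ is {\em adapted} to a compact set $K$ if $f$ embeds $K$ and $\theta$ is a formal immersion on $X$ which equals $df$ over $K$. It {\em extends} to a compact set $K'\supset K$ if for every $\epsilon>0$ there are a pair $(f',\theta')$ adapted to $K'$ and a homotopy of formal immersions $\theta_t$ from $\theta$ to $\theta'$ such that
\[
|f'-f|<\epsilon\quad\text{and}\quad|\theta_t-\theta|<\epsilon\quad\text{on $K$, for all $t$}.
\]
Here we use a fixed Hermitian metric on $X$. Such extensions can be composed.

\begin{corollary}\label{cor:noncrit}
Let $\rho$ be a smooth strongly plurisubharmonic function on a Stein open subset of $X$. Assume that $\{\rho\le b\}$ is compact and that $\rho$ has no critical values in $[a,b]$, where $a\le b$. Then every pair adapted to $K=\{\rho\le a\}$ extends to $K'=\{\rho\le b\}$, and the new map $f'$ can be chosen such that $f'(K')$ is polynomially convex.
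\end{corollary}

\begin{proof}
The map $f'$ is given by Lemma \ref{lem:chain} and Propositions \ref{prop:bump} and \ref{prop:convex}, applied in the Stein open subset. Over $K$, the segment from $\theta$ to $df'$ consists of injective bundle maps close to $\theta$. Formal immersions are sections of a fibre bundle, and $K$ is a deformation retract of $K'$. Hence this segment extends to a homotopy from $\theta$ to $df'$ over $K'$, and then to a homotopy of formal immersions on $X$ starting at $\theta$.
\end{proof}

\section{Extending an embedding across a critical level}\label{sec:crit}

Let $\rho$ be a strongly plurisubharmonic Morse exhaustion function on $X$ with at most one critical point on each level, and write $X_s=\{\rho\le s\}$. After a small perturbation of $\rho$ we may assume that near each critical point $p$ it has the form
\begin{equation}\label{eq:nice}
\rho=\rho(p)-\sum_{j\le k}x_j^2+\sum_{j>k}x_j^2+\sum_{j=1}^n\lambda_jy_j^2,
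\end{equation}
where $k\le n$ is the index, $\lambda_j>1$ for $j\le k$, and $\lambda_j\ge1$ for $j>k$ (see \cite[Sect.\ 3.10]{F17}). The coordinates $z_j=x_j+\mathrm iy_j$ arise by a linear change from any given chart, so we may take $z_j\in\Oscr(X)$.

Fix a critical point $p$ and normalize $\rho(p)=0$. If $k\ge1$, let $M$ be a small closed disc centred at $p$ in the totally real plane with coordinates $x_1,\dots,x_k$. We use four known results.

\begin{enumerate}[\rm (A)]
\item For every small $c>0$ there are a number $t\in(0,c)$ and a smooth strongly plurisubharmonic function $\tau$ on $\{\rho<3c\}$, without critical values in $(0,2c]$, such that
\[
X_{-c}\cup M\subset\{\tau\le0\}\subset X_{-t}\cup M,\qquad X_c\subset\{\tau\le2c\}\Subset\{\rho<3c\}.
\]
See \cite[Lemma 6.7]{F03} or \cite[Sect.\ 3.11]{F17}.

\item For small $s>0$, a function which is holomorphic near $X_{-s}$ and smooth on $M$ can be approximated, uniformly on $X_{-s}$ and in $\Cscr^1(M)$, by functions holomorphic near $X_{-s}\cup M$. See \cite[Theorem 8.33]{CE12} and \cite[Sect.\ 3.8]{F17}.

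\item Let $M'$ be a closed disc of dimension at most $q$, let $u:M'\to\C^q$ be continuous, and let $\vartheta:TM'\otimes\C\to M'\times\C^q$ be an injective complex bundle map. Assume that near $bM'$ the map $u$ is smooth with complexified differential $\vartheta$. Then $u$ is a uniform limit of smooth maps, equal to $u$ near $bM'$, whose complexified differentials are injective and are homotopic to $\vartheta$ through injective bundle maps, relative to a neighbourhood of $bM'$. This is Gromov's h-principle for totally real immersions; see \cite[Sect.\ 2.4]{Gromov} and \cite[Chaps.\ 18--19]{EM}.

\item The complement of a compact polynomially convex set in $\C^q$, $q\ge 2$, is $(q-1)$-connected \cite{F94}.
\end{enumerate}

\begin{proposition}\label{prop:crit}
For all sufficiently small $c>0$, every pair $(f,\theta)$ adapted to $X_{-c}$ extends to $X_c$.
\end{proposition}

\begin{proof}
Take $c$ so small that $p$ is the only critical point in $\{-c\le\rho\le3c\}$.

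If $k=0$, then one component of $X_c$ is a small ball around $p$. The pair extends to the other components by Corollary \ref{cor:noncrit}. We embed the ball by the coordinates $z_j$, followed by a translation which makes its image disjoint from the rest. Any two formal immersions over a ball are homotopic, so $\theta$ can be adjusted near the ball.

Now let $k\ge1$, and let $t$ and $\tau$ be as in (A). By Corollary \ref{cor:noncrit} we may assume that $(f,\theta)$ is adapted to $X_{-t/4}$ and that $f(X_{-t/4})$ is polynomially convex. Then so is $f(X_{-t})$, by Lemma \ref{lem:criterion} (b).

\smallskip
{\em Step 1: A smooth extension to $M$.}
The map $f$ takes the $(k-1)$-sphere $M\cap\{\rho=-t/4\}$ into $\C^q\setminus f(X_{-t})$. By (D), $f$ extends from $X_{-t/4}$ to a continuous map $u$ on $X_{-t/4}\cup M$ such that $u(M\setminus X_{-t})$ avoids $f(X_{-t})$.

Apply (C) to the disc $M'=M\cap\{\rho\ge-t/2\}$ and the restriction of $\theta$ to $TM'\otimes\C\subset TX|_{M'}$. We obtain a new map $u$, equal to $f$ near $X_{-t/2}$ and smooth on $M$, whose complexified differential on $M$ is injective. The compact set $u(M')$ still avoids $f(X_{-t})$. Since $2k<2q$, a generic small perturbation supported in the interior of $M'$ makes $u$ injective on $M$. Then $u$ is injective on $X_{-t}\cup M$.

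Restriction of injective linear maps to a subspace is a fibration. Hence the homotopy in (C) lifts, and we can deform $\theta$, keeping it fixed over $X_{-t/2}$, so that $\theta=du$ on $TM$.

\smallskip
{\em Step 2: Holomorphic approximation.}
By (B) there is a map $F_0$, holomorphic near $X_{-t/2}\cup M$, which is close to $f$ on $X_{-t/2}$ and close to $u$ in $\Cscr^1(M)$. Along $M$, the differential $dF_0$ is then close to $\theta$ on the vectors $\partial/\partial z_j$ with $j\le k$. To correct the other directions, consider the continuous maps
\[
e_j=(\theta-dF_0)(\partial/\partial z_j):M\to\C^q,\qquad j>k .
\]
They are small on $M\cap X_{-3t/4}$ by the Cauchy estimates. After cutting them off there and smoothing, we get from (B) maps $a_j$, holomorphic near $X_{-7t/8}\cup M$, which are small on $X_{-7t/8}$ and uniformly close to $e_j$ on $M$. Put
\[
F=F_0+\sum_{j>k}z_ja_j .
\]
The functions $z_j$ with $j>k$ vanish on $M$. Thus $F=F_0$ on $M$, and $dF$ is close to $\theta$ along $M$. Also, $F$ is close to $f$ on the fixed neighbourhood $X_{-7t/8}$ of $X_{-t}$.

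It follows that $F$ is immersive on $X_{-t}\cup M$. Each point of this set has a relative neighbourhood on which all sufficiently good approximations $F$ are injective. For points of $X_{-t}$ this follows from the approximation on $X_{-7t/8}$, and for the other points from the approximation in $\Cscr^1(M)$. Since $u$ is injective on the compact set $X_{-t}\cup M$, so is $F$. Hence $F$ embeds $X_{-t}\cup M$.

\smallskip
{\em Step 3: Conclusion.}
By (A), for small $s>0$ the map $F$ embeds $\{\tau\le s\}$ and $dF$ is close to $\theta$ there. A linear homotopy, cut off outside this set, gives a pair adapted to $\{\tau\le s\}$. By Corollary \ref{cor:noncrit} applied to $\tau$, this pair extends to $\{\tau\le2c\}\supset X_c$. All changes made on $X_{-c}$ were arbitrarily small.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

Choose $\rho$ as in Section \ref{sec:crit} such that $\rho<0$ on $K$, zero is a regular value, and $(f_0,\theta)$ is adapted to $K_0=\{\rho\le0\}$. If no map $f_0$ is given, take $\rho>0$. Let $0<c_1<c_2<\cdots$ be regular values tending to infinity, and put $K_j=\{\rho\le c_j\}$.

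\smallskip
{\em Step 1: An injective immersion.}
Put $\theta_0=\theta$. Corollary \ref{cor:noncrit} and Proposition \ref{prop:crit} give pairs $(f_j,\theta_j)$ adapted to $K_j$ such that $f_j(K_j)$ is polynomially convex for $j\ge1$. Moreover, $f_{j+1}$ is as close as desired to $f_j$ on $K_j$, and $\theta_j$ is joined to $\theta_{j+1}$ by a homotopy which is as small as desired over $K_j$.

If the errors decrease fast enough, then $f_j$ converges to a holomorphic map $g:X\to\C^q$ which is close to $f_0$ on $K$. We can make $g$ so close to $f_{j+1}$ on $K_{j+1}$ that $g$ embeds $K_j$ and, by Lemma \ref{lem:criterion} (b), $g(K_j)$ is polynomially convex. Thus $g$ is an injective immersion. The concatenation of the homotopies converges locally uniformly and joins $\theta$ to $dg$.

\smallskip
{\em Step 2: An embedding of the normal bundle.}
The map $g$ need not be a homeomorphism onto its image. We correct this by the argument of Forstneri\v c and Wold \cite{FWtubes}, which also gives (ii).

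Let $N\subset X\times\C^q$ be a holomorphic subbundle complementary to the image of $dg$. For $s>0$ and $j\ge1$ put
\[
G_s(x,v)=g(x)+sv,\qquad L_j=\{(x,v)\in N:x\in K_j,\ |v|\le j\}.
\]
The sets $L_j$ are $\Oscr(N)$-convex and exhaust $N$. The map $G_1$ is biholomorphic near $K_j$ in $N$. By Lemma \ref{lem:criterion} (b) there are numbers $s_1>s_2>\cdots>0$ such that, for $0<s\le s_j$, the map $G_s$ embeds $L_{j+1}$ and takes its compact $\Oscr(N)$-convex subsets to polynomially convex sets. In particular, $G_s(\mathring L_{j+1})$ is a Runge domain.

Theorem \ref{th:AL} therefore applies to the isotopy
\[
G_s\circ G_{s_{j+1}}^{-1},\qquad s_{j+1}\le s\le s_j,
\]
on $G_{s_{j+1}}(\mathring L_{j+1})$. Note that this isotopy fixes $g(\mathring K_{j+1})$ pointwise. Let $\Phi_{j,t}$ $(t\in[0,1])$ be an approximating path of automorphisms starting at the identity. Define inductively
\[
\Psi_1=\mathrm{Id},\qquad\Psi_{j+1}=\Psi_j\circ\Phi_{j,1},\qquad\Theta_j=\Psi_j\circ G_{s_j}.
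\]
Each $\Theta_j$ embeds $L_j$ with polynomially convex image. Since $\Phi_{j,t}$ is chosen after $\Psi_j$, we can make $\Theta_{j+1}$ as close as desired to $\Theta_j$ on $L_j$.

As in Step 1, we can arrange that $\Theta_j$ converges to a holomorphic map $\Theta:N\to\C^q$ which embeds every $L_j$ with polynomially convex image. Hence $\Theta$ is a biholomorphic map onto a Runge domain. Its restriction $f$ to the zero section is an embedding with normal bundle $N$, and $f$ is close to $g$ on $K_1$. This proves (ii) and the approximation statement.

Finally, $\Psi_j\circ\Phi_{j,t}\circ g$ is a homotopy of immersions of $X$ from $\Psi_j\circ g$ to $\Psi_{j+1}\circ g$, and it can be made as small as desired on $K_j$, together with its derivatives. The concatenation of these homotopies joins $dg$ to $df$ through formal immersions. This proves (i). \qed

\begin{thebibliography}{99}\small

\bibitem{AL} E. Anders\'en and L. Lempert. On the group of holomorphic automorphisms of $\C^n$. {\em Invent. Math.} 110 (1992), 371--388.

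\bibitem{BN} S. R. Bell and R. Narasimhan. Proper holomorphic mappings of complex spaces. In {\em Several Complex Variables VI}, Encyclopaedia Math. Sci. 69, Springer, 1990, 1--38.

\bibitem{Bishop} E. Bishop. Mappings of partially analytic spaces. {\em Amer. J. Math.} 83 (1961), 209--242.

\bibitem{CE12} K. Cieliebak and Y. Eliashberg. {\em From Stein to Weinstein and Back}. Amer. Math. Soc., 2012.

\bibitem{CE15} K. Cieliebak and Y. Eliashberg. The topology of rationally and polynomially convex domains. {\em Invent. Math.} 199 (2015), 215--238.

\bibitem{EG92} Y. Eliashberg and M. Gromov. Embeddings of Stein manifolds of dimension $n$ into the affine space of dimension $3n/2+1$. {\em Ann. of Math.} 136 (1992), 123--135.

\bibitem{EM} Y. Eliashberg and N. Mishachev. {\em Introduction to the h-Principle}. Amer. Math. Soc., 2002.

\bibitem{Forster} O. Forster. Plongements des vari\'et\'es de Stein. {\em Comment. Math. Helv.} 45 (1970), 170--184.

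\bibitem{F94} F. Forstneri\v c. Complements of Runge domains and holomorphic hulls. {\em Michigan Math. J.} 41 (1994), 297--308.

\bibitem{F03} F. Forstneri\v c. Noncritical holomorphic functions on Stein manifolds. {\em Acta Math.} 191 (2003), 143--189.

\bibitem{F17} F. Forstneri\v c. {\em Stein Manifolds and Holomorphic Mappings}, 2nd ed. Springer, 2017.

\bibitem{F18} F. Forstneri\v c. Holomorphic embeddings and immersions of Stein manifolds: a survey. In {\em Geometric Complex Analysis}, Springer, 2018, 145--169.

\bibitem{FRi} F. Forstneri\v c and T. Ritter. Oka properties of ball complements. {\em Math. Z.} 277 (2014), 325--338.

\bibitem{FR} F. Forstneri\v c and J.-P. Rosay. Approximation of biholomorphic mappings by automorphisms of $\C^n$. {\em Invent. Math.} 112 (1993), 323--349.

\bibitem{FWtubes} F. Forstneri\v c and E. F. Wold. Runge tubes in Stein manifolds with the density property. {\em Proc. Amer. Math. Soc.} 148 (2020), 569--575.

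\bibitem{FWMRL} F. Forstneri\v c and E. F. Wold. Holomorphic families of Fatou--Bieberbach domains and applications to Oka manifolds. {\em Math. Res. Lett.} 27 (2020), 1697--1706.

\bibitem{FWOka} F. Forstneri\v c and E. F. Wold. Oka domains in Euclidean spaces. {\em Int. Math. Res. Not.} 2024, 1801--1824.

\bibitem{Gromov} M. Gromov. {\em Partial Differential Relations}. Springer, 1986.

\bibitem{GE71} M. Gromov and Y. Eliashberg. Nonsingular mappings of Stein manifolds. {\em Funct. Anal. Appl.} 5 (1971), 156--157.

\bibitem{GR} R. C. Gunning and H. Rossi. {\em Analytic Functions of Several Complex Variables}. Prentice-Hall, 1965.

\bibitem{Kusakabe} Y. Kusakabe. Oka properties of complements of holomorphically convex sets. {\em Ann. of Math.} 199 (2024), 899--917.

\bibitem{Kut05} F. Kutzschebauch. Anders\'en--Lempert theory with parameters: a representation theoretic point of view. {\em J. Algebra Appl.} 4 (2005), 325--340.

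\bibitem{Kut20} F. Kutzschebauch. Manifolds with infinite dimensional group of holomorphic automorphisms and the Linearization Problem. arXiv:1903.00970.

\bibitem{Sch} J. Sch\"urmann. Embeddings of Stein spaces into affine spaces of minimal dimension. {\em Math. Ann.} 307 (1997), 381--399.

\end{thebibliography}

\end{document}
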